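# Central linkages and matching minors in bipartite graphs

Claude

*Autonomous unpublished manuscript*

**Abstract**

Can $k$ given pairs of vertices in a bipartite graph be joined by disjoint paths whose deletion leaves a graph with a perfect matching? Does a bipartite graph have a given graph $H$ as a matching minor? For $H=K_{3,3}$ the second question is equivalent to Pólya's permanent problem and to the even directed circuit problem.

We prove that both questions can be answered in deterministic polynomial time, for every fixed $k$ and every fixed $H$. The algorithm rests on a structural theorem: the edges that are used by every solution of a linkage problem cannot be highly connected to one another.

## 1. Introduction

Pólya asked when the permanent of a 0-1 matrix can be turned into a determinant by changing the signs of some entries. This is possible exactly when the bipartite graph of the matrix has a Pfaffian orientation. To describe those graphs we use the terminology of Robertson, Seymour and Thomas [15].

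Graphs are finite and simple. A subgraph $K$ of $G$ is *central* if $G\setminus V(K)$ has a perfect matching. An *even subdivision* of $H$ results from replacing its edges by internally disjoint paths, each with an even number of vertices. The graph $G$ *contains* $H$ if some central subgraph of $G$ is an even subdivision of $H$. To *bicontract* a vertex of degree two is to contract both its edges and delete parallel edges. The graph $G$ *weakly contains* $H$, or has $H$ as a *matching minor*, if $H$ can be obtained from a central subgraph of $G$ by bicontractions. The following theorem is due to Little [9].

**1.1.** *The bipartite graphs with a Pfaffian orientation are precisely those that do not contain $K_{3,3}$.*

As observed in [15], this does not by itself give an algorithm, since one still needs a test for containment. The authors of [15], and independently McCuaig [10], obtained such a test from an exact description of the graphs not containing $K_{3,3}$. That method is particular to $K_{3,3}$. For ordinary minors, Robertson and Seymour [13] gave a polynomial-time test for every fixed graph. Our main result is its counterpart for matching minors.

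**1.2.** *For every graph $H$ there are polynomial-time algorithms to decide whether an input bipartite graph contains $H$, and whether it weakly contains $H$.*

Giannopoulou, Kreutzer and Wiederrecht [3] asked for the complexity of matching minor testing. They gave polynomial-time algorithms when $H$ is planar and matching covered, and when the input has bounded perfect matching width. Further structure theory was developed in [4] and [6]. As far as we know, the general case remained open.

We deduce 1.2 from a result about disjoint paths. Call the color classes of a bipartite graph $G$ *black* and *white*. A *pattern* of order $k$ is a set $\pi$ of $k$ disjoint pairs of vertices, called *terminals*, each pair having one vertex of each color. A *$\pi$-linkage* is a union of $k$ disjoint paths joining these pairs. A *solution* for $(G,\pi)$ is a pair $(P,M)$, where $P$ is a $\pi$-linkage and $M$ is a perfect matching of $G\setminus V(P)$. The solution *uses* the edges in $E(P)\cup M$.

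**1.3.** *For every $k$ there is a polynomial-time algorithm which, given a bipartite graph $G$ and a pattern $\pi$ of order $k$, finds a solution or determines that there is none.*

This is the matching linkage problem of Giannopoulou and Wiederrecht [5], who solved the case $k=2$ using the structure theorem of [10] and [15]. (Their formulation treats the terminals differently, and reduces to ours by trying all choices of the edges at the terminals.)

Two facts indicate the limits of 1.3. If the paths must alternate with respect to a *prescribed* perfect matching, we obtain the directed disjoint paths problem, which is NP-complete for $k=2$ by [2]. If $G$ has a unique perfect matching, 1.3 becomes the theorem of Fortune, Hopcroft and Wyllie [2] on acyclic digraphs. That special case is W[1]-hard [16], so the exponent in 1.3 must depend on $k$ unless FPT $=$ W[1].

Here is the structural theorem behind 1.3. An edge is *essential* for $(G,\pi)$ if every solution uses it. For a perfect matching $M_0$, let $D(G,M_0)$ be the digraph obtained by directing all edges from black to white and contracting $M_0$. We identify a set of its vertices with the corresponding set of vertices of $G$.

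**1.4.** *For every $k$ there exists $\theta$ with the following property. Let $G$ be bipartite, let $\pi$ be a pattern of order $k$ that has a solution, and let $M_0$ be a perfect matching of $G$. For every $S\subseteq M_0$ there exists $Z\subseteq M_0$ with $|Z|\le\theta$ such that every strong component of $D(G,M_0)\setminus Z$ either*

(i) *includes at most $3|S|/4$ members of $S$, or*

(ii) *includes no end of an essential edge.*

We need one result from the theory of graph minors, the unique linkage theorem of Robertson and Seymour [14]. See [1] for recent bounds.

**1.5.** *For every $k$ there exists $w$ with the following property. Suppose that $k$ disjoint paths in a graph cover all its vertices, and that no other set of $k$ disjoint paths joins the same pairs of ends. Then the graph has tree-width at most $w$.*

The proof is organized as follows. A rerouting supplied by 1.5 need not be central. In Section 2 we repair this inside certain configurations, called cables. In Section 3 we show how to enlarge cables, and deduce that an uncovered vertex can be moved across a linkage without changing its pattern. Section 4 introduces a measure of connectivity. In Section 5 we show that a solution can be moved off many vertices of any highly connected set, and in Section 6 we derive 1.4. The algorithm is in Section 7. It builds the lexicographically least solution by dynamic programming, and uses 1.4 only in its analysis. In Section 8 we deduce 1.2.

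We make no attempt to optimize the constants, which are very large. From now on $G$ is bipartite and $\pi$ is a pattern of order $k\ge1$.

## 2. Cables

If $M$ is a matching of $G$, let $\vec G(M)$ be obtained by directing the edges of $M$ from white to black and all other edges from black to white. If $P$ is a $\pi$-linkage and $M$ is a matching of $G\setminus V(P)$, let $\overline M$ be the union of $M$ and the unique perfect matching of $P$. Each path of $P$ is a directed path of $\vec G(\overline M)$.

**2.1.** *If $P$ and $P'$ are distinct $\pi$-linkages, then some vertex is incident with both an edge of $E(P')-E(P)$ and an edge of $E(P)-E(P')$.*

*Proof.* Some path of $P'$ has an edge not in $P$. Follow it from a terminal to the first such edge. The vertex reached has the same degree in $P$ as in $P'$. □

Fix a solution $(P,M)$. An *ear* is a nontrivial directed path of $\vec G(\overline M)$ with both ends in $P$ and with no edge or internal vertex in $P$. It runs from a black vertex, its *tail*, to a white vertex, its *head*, and its internal vertices are matched to each other by $M$.

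Let $\mathcal E$ be a set of disjoint ears. We write $G(\mathcal E)$ for the spanning subgraph formed by $P$, $M$ and the members of $\mathcal E$. We say that $\mathcal E$ *reroutes* $P$ if $G(\mathcal E)$ has a solution $(P',M')$ with $P'\ne P$.

A *switch* is a union $C$ of disjoint circuits, each made of subpaths of $P$ and members of $\mathcal E$, and each having a cyclic orientation in which all its ears run from tail to head. Let $P\triangle C$ be the graph formed by the edges in exactly one of $P$ and $C$.

**2.2.** *If $C$ is a switch, then $P\triangle C$ is a disjoint union of circuits and of $k$ paths whose ends are the terminals. If these paths form a $\pi$-linkage $P'$, then $G(\mathcal E)$ has a solution $(P',M')$.*

*Proof.* The first assertion follows by considering degrees. Each maximal subpath of $P$ in $C$ joins a head to a tail, so its interior has a perfect matching. So does each circuit of $P\triangle C$. The remaining vertices outside $P'$ are matched to each other by $M$. □

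A *cable of length $n$* consists of the following:

(i) a loopless digraph whose vertices are disjoint subpaths of $P$, called *wires*;

(ii) a partition of each wire into $n$ nonempty subpaths, called *cells*, numbered from one end (the *left*) to the other (the *right*); and

(iii) for each edge $VW$ of the digraph and each $g\in\{1,\dots,n\}$, an ear with tail in the $g$th cell of $V$ and head in the $g$th cell of $W$.

The ears in (iii) are called *rungs*, and must be pairwise disjoint. The $g$th *column* is the union of the $g$th cells. We may *restrict* a cable to an interval of columns, shortening its wires accordingly. We may also *merge* consecutive columns, retaining one rung for each edge of the digraph in each new column.

A cable is *unilateral* if for every two wires its digraph has a directed path from one to the other. Its strong components are then linearly ordered, so there is a first and a last one. The goal of this section is the following.

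**2.3.** *For every $k$ there exist $q$ and $n$ such that the rungs of every unilateral cable with $q$ wires and length at least $n$ reroute $P$.*

The *span* of two wires in the same path of $P$ is the minimal subpath including both.

**2.4.** *For all $k$ and $d$ there exists $N=N(k,d)$ with the following property. Consider $N$ disjoint cables of length $2d$, the digraph of each being a directed path with at least two and at most $d$ wires. Suppose that the first and last wires of each cable lie in the same path of $P$, and that the resulting $N$ spans are disjoint. Then the rungs of these cables reroute $P$.*

*Proof.* Order $V(P)$ linearly, one path after another. By Ramsey's theorem we can choose $\max(d,3)$ of the cables, the $t$th having wires $V_1^t,\dots,V_r^t$ in order, such that the path of $P$ including $V_i^t$ depends only on $i$, and whether $V_i^s$ precedes $V_j^t$ depends only on $i$, $j$ and the sign of $s-t$. Each sequence $V_i^1,V_i^2,\dots$ is then monotone.

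For distinct $i$ and $j$ there are two possibilities. Suppose first that, for $s<t$, the order of $V_i^s,V_j^t$ agrees with the order of $V_i^t,V_j^s$. Then all the wires $V_i^t$ precede all the wires $V_j^t$, or vice versa. (For equal superscripts, use that $V_i^2$ lies between $V_i^1$ and $V_i^3$.) Otherwise the two sequences lie in the same path and run in the same direction, and the spans of the pairs $V_i^t,V_j^t$ are disjoint. In that case call $i$ and $j$ *interleaved*.

By hypothesis $1$ and $r$ are interleaved. Choose interleaved $a<b$ with $\ell=b-a$ minimum. Let $U_0$ be the minimal subpath of $P$ including all $V_a^t$ and $V_b^t$. For $0<i<\ell$ let $U_i$ be the minimal subpath including all $V_{a+i}^t$. By the minimality of $\ell$ these paths are disjoint. Traverse each in the order of increasing $t$. Reversing the numbering of the cables if necessary, we may assume that $V_a^t$ comes before $V_b^t$ on $U_0$.

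In the $t$th cable choose a rung from $V_i^t$ to $V_{i+1}^t$ for each $i$ with $a\le i<b$. Take the first in column $d$. Take each later one in a column adjacent to that of its predecessor, so that its tail comes before the head of its predecessor. On each $U_i$ we now have a tail followed by a head. The subpaths between them, together with the rungs, form a switch $C_t$. Its effect is to join the earlier part of $U_i$ to the later part of $U_{i+1}$, with indices modulo $\ell$.

Since $\ell$ such shifts compose to the identity, $P\triangle(C_1\cup\dots\cup C_\ell)$ is a $\pi$-linkage. It differs from $P$, and the result follows from 2.2. □

The next lemma is a consequence of 1.5 of a familiar kind; compare [7]. Take disjoint nontrivial subpaths of $P$ that include no terminal. Deleting their edges and internal vertices leaves a set of *outer paths*. Place the ends of the chosen subpaths on a circle. A *diagram* is a set of disjoint chords between these points which, together with some of the outer paths, forms a $\pi$-linkage.

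**2.5.** *For every $k$ there exists $f$ such that if there is a diagram, then there is one with at most $f$ chords.*

*Proof.* Cut the circle open into a horizontal line, with the chords above it. The *height* of a chord is one more than the greatest height of a chord beneath it, or one if there is none. Choose a diagram with as few chords as possible and, subject to that, with minimum total height.

No region is incident with two chords from the same path of the linkage. Otherwise the subpath beginning with one of them and ending with the other could be replaced by a single chord in that region. Hence there are at most $k$ outermost chords, and at most $k$ immediately beneath any chord. It remains to bound the greatest height $h_0$.

Draw each chord of height $h$ as two vertical legs of length $h$ and a horizontal top. Let $\Gamma$ consist of the outer paths in use, the legs subdivided at all integer heights, and, at each positive integer height, the horizontal segments between consecutive vertices. The diagram gives a $\pi$-linkage $L$ covering $V(\Gamma)$.

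Any $\pi$-linkage $L'$ in $\Gamma$ gives a diagram with no more chords, and hence with the same number of chords and at least the same total height. By induction on $h$, a subpath of $L'$ representing a chord of height $h$ reaches height at least $h$. Thus $L'$ uses all the vertical edges, and therefore all the outer paths in $\Gamma$. The symmetric difference of $L$ and $L'$ has all degrees even and lies in a union of disjoint horizontal paths, so $L'=L$.

By 1.5 the tree-width of $\Gamma$ is bounded. On the other hand, $h_0$ nested chords give a square grid minor of side $\lfloor h_0/2\rfloor$ in $\Gamma$. Hence $h_0$ is bounded. □

**2.6.** *For every $k$ there exist $q$ and $n$ such that, if the digraph of a cable of length at least $n$ is a directed path with $q$ wires, then its rungs reroute $P$.*

*Proof.* Let $f$ be as in 2.5, let $d=4f+2k+1$, and let $N=N(k,d)$. Take $q$, and then $n$, sufficiently large. Picture the wires as horizontal *rows*, with each rung going up to the next row. After discarding the first and last columns, no row includes a terminal. Divide the rows into *windows* of $d$ consecutive rows.

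(1) *We may assume that there are three windows, and $d$ disjoint subpaths of $P$ each including one row from each of the three.*

Consider the spans of all pairs of rows that lie in the same window and the same path of $P$. If $N$ of these spans are disjoint, give each its own interval of $2d$ columns and apply 2.4. Otherwise, since the spans are intervals, a set $T$ of fewer than $N$ vertices meets them all. The rows of any window avoiding $T$ lie in $d$ distinct components of $P\setminus T$. There are fewer than $k+N$ components, so three windows determine the same set of components. This proves (1).

Call these windows *low*, *middle* and *high*, in their natural order, and call the $d$ subpaths *segments*. The middle rows cross a rectangle and form a diagram. By 2.5 there is a diagram with at most $f$ chords, and it uses at most $f+k$ outer paths.

Draw its chords disjointly in the rectangle, each being a whole row or consisting of two horizontal parts along rows and one *vertical*. To do so, nest the chords with both ends on the left within the left third, and treat the right side similarly. Let the other chords turn in the middle third, first the rising ones from the top down and then the falling ones from the bottom up. Give the verticals distinct horizontal coordinates. There is at least one vertical, since otherwise the new linkage would be $P$, which needs $d>f$ chords.

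Let $P_0$ be the union of the outer paths in use and the horizontal parts of the chords. The rest of $P$ consists of *spare paths*. Their ends are the ends of the verticals, which we call *junctions*.

A segment that meets an outer path includes one of the at most two middle rows next to that outer path. Hence at least $d-2(f+k)\ge2f$ segments avoid the outer paths in use. Their middle rows have no chord ends, so each of these segments lies in a spare path. Orient the spare paths so that at least $f$ of these segments are *ascending*, meaning that they visit their low row before their high row.

We shall turn this orientation into a switch. Call the bottom of a vertical *wrong* if its spare path is oriented away from it, and the top of a vertical *wrong* if its spare path is oriented toward it. There are as many spare paths as verticals. Counting their initial ends shows that there are equally many wrong bottoms and wrong tops. Pair them, and assign a different ascending segment to each pair.

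For a wrong bottom $\beta$, paired with a wrong top $\tau$ and a segment $R$, proceed as follows. Choose a point $\beta'$ close to $\beta$ on its spare path, and reverse the piece between them. Do the same with a point $\tau'$ close to $\tau$. Let $\lambda$ be the point of the low row of $R$ directly below $\beta'$, and let $\mu$ be the point of the high row of $R$ directly above $\tau'$. Reverse $R$ between $\lambda$ and $\mu$. The orientation now converges at $\lambda$ and $\tau'$, and diverges at $\beta'$ and $\mu$. Call the lines from $\lambda$ up to $\beta'$ and from $\tau'$ up to $\mu$ *lifts*.

No junction is now wrong. We may assume that all verticals and lifts have distinct horizontal coordinates. Give each of them its own long interval of columns, in the same left-to-right order. A row strictly between the ends of such a line crosses its interval oriented left, oriented right, or unoriented (as part of $P_0$). The last possibility does not occur for a vertical.

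*Replacing a vertical.* Choose one rung between each two consecutive rows, so that on every intermediate row the tail of the upper rung comes before the head of the lower rung in the orientation of that row. Adjacent columns can be used for successive rungs. Remove the orientation between that tail and head. Place the two junctions at the tail of the lowest rung and the head of the highest. The rungs and the newly unoriented pieces form a path between the junctions.

*Replacing a lift.* Choose two rungs between each two consecutive rows, working upward. On the bottom row, leave the piece between the two tails unoriented, with the rest oriented toward them. On each later row, leave the piece between the two heads unoriented, and proceed as follows.

(a) On the top row, the rest is oriented away from the heads.

(b) On an unoriented intermediate row, choose the next two tails so that both heads lie between them. Orient the row from each head to the tail on its side.

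(c) On an oriented intermediate row, choose the next tails $x,x'$ so that they and the heads $z,z'$ occur in the order $x,x',z,z'$. Leave the piece between $x$ and $x'$ unoriented, and reverse the piece between $x'$ and $z$.

Orient all chosen rungs upward. Every vertex now has equal in- and out-degree, so the oriented edges form a switch $C$.

Consider $P\triangle C$. At each level of a lift, the two rungs and the piece between their heads form a path joining their tails. If the tails lie on a row of type (b), this path replaces the part of that row between them. Otherwise it closes up to a circuit. Thus the paths of $P\triangle C$ follow the diagram, apart from these detours, and form a $\pi$-linkage. This linkage uses a rung, and the result follows from 2.2. □

*Proof of 2.3.* Let $q_0$ be the number of wires required in 2.6, and let $q=2kq_0N(k,q_0)$. We may assume that the digraph has no directed path with $q_0$ wires. Being unilateral, it has fewer than $q_0$ strong components. Hence some strong component has $2N(k,q_0)$ wires in one path of $P$. Pair these consecutively along that path, so that their spans are disjoint. Each pair is joined by a directed path of fewer than $q_0$ wires. Give each pair its own interval of $2q_0$ columns, and apply 2.4. □

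## 3. Growing a cable

The first lemma finds sets that an ear can leave only by leaving the cable.

**3.1.** *Consider a cable with $r$ wires and length at least $4rm\cdot r!$, whose digraph is strongly connected. Let $\mathcal E$ be a set of disjoint ears including its rungs. Mark an edge in each cell of one wire. Then either*

(i) *$G(\mathcal E)$ has a solution whose linkage omits a marked edge, or*

(ii) *after restricting the cable to some interval of columns, there are sets $X_1,\dots,X_m$, no two meeting the same column, with the following properties. Each $X_i$ consists of one subpath of each wire and includes a whole column. Every member of $\mathcal E$ with tail in $X_i$ and head on a wire has its head in $X_i$.*

*Proof.* Divide the columns into $r!$ intervals of length at least $4rm$. For such an interval $J$, let $D^+(J)$ consist of the wires restricted to $J$ and directed to the right, together with the members of $\mathcal E$ having both ends on them. Define $D^-(J)$ similarly, with the wires directed to the left.

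A directed circuit $C$ in either digraph is a switch. Within $J$, the graph $P\triangle C$ joins the $r$ left ends of the wires to their $r$ right ends according to some permutation, and may also have circuits. To see this, keep the directions of the ears in $C$, and reverse the wire edges not in $C$.

Suppose that every interval has such a circuit through a marked edge. Two of the $r!+1$ partial products of the corresponding permutations are equal. Thus the circuits in some nonempty run of consecutive intervals form a switch that preserves the pattern, and (i) holds by 2.2.

We may therefore choose $J$ with no such circuit. Fix a column $g$ of $J$, and let $X^+$ and $X^-$ be the sets of wire vertices reachable from it in $D^+(J)$ and $D^-(J)$.

We claim that $X^+$ meets no column $h\le g-2r$. Suppose that a vertex $v$ in such a column is reachable from a vertex $u$ in column $g$. From $v$, using rungs in successive columns, we can reach the marked wire by column $h+r-1$. We can then traverse a marked edge, reach the wire of $u$ by column $h+2r-1$, and continue to $u$. So a marked edge lies in a closed directed walk, and hence in a directed circuit, a contradiction.

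Similarly $X^-$ meets no column $h\ge g+2r$. The set $X^+$ is a final part of each wire, and $X^-$ is an initial part. Taking $X^+\cap X^-$ for $m$ columns $g$ spaced $4r$ apart gives (ii). □

**3.2.** *For all $k,r,n$ there exists $m$ with the following property. Consider a unilateral cable with $r$ wires and last strong component $K$. Suppose that there are $m$ ears, disjoint from each other and from the rungs, with tails on wires of $K$ in distinct columns and heads on no wire of $K$. Then a unilateral cable of length $n$ can be obtained by restricting, merging, and adding to the digraph a new edge from $K$ to an old wire or to one new wire. The rungs of the new edge are among the given ears.*

*Proof.* Passing to a large subset, assume that all the tails lie on one wire. Assume also that all the heads lie on one wire, or all lie in one component of the graph obtained from $P$ by deleting the wires.

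In the second case, the Erdős–Szekeres theorem gives $n$ ears whose heads are in monotone order relative to their tails. Merge columns so that each has one of these tails. Take as a new wire the minimal path including the heads, with one head in each cell.

In the first case, associate with each ear the interval of columns from its tail to its head. If $n$ of these intervals are disjoint, merge columns so that each new column includes one of them. Otherwise many intervals share a column $p$. By symmetry we may assume that many of these ears have tails strictly to the left of $p$. Restricting to the columns left of $p$ puts us in the second case. □

Each application of 3.2 adds an edge to the digraph, so after at most $q^2$ applications a cable has $q$ wires. We shall use this twice. Each step will turn a sufficiently long cable into one of any prescribed length, so all the lengths can be fixed in advance by working backward.

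**3.3.** *For all $k$ and $m$ there exists $t$ with the following property. Suppose that $(G,\pi)$ has a solution. Let $X$ be a set of white vertices and $Y$ a set of black vertices such that $|X|=|Y|\ge t$ and $G\setminus(X\cup Y)$ has a perfect matching. Let $G^+$ be obtained by adding a black vertex $h$ adjacent to all of $X$. Then $G^+$ has a $\pi$-linkage $P'$ such that, for at least $m$ vertices $y\in Y-V(P')$, the graph $G^+\setminus(V(P')\cup\{y\})$ has a perfect matching.*

*Proof.* Let $N$ be a perfect matching of $G\setminus(X\cup Y)$. Choose a solution $(P,M)$ that uses as few edges outside $N$ as possible.

(1) *Every solution $(P',M')$ using only edges of $E(P)\cup M\cup N$ has $P'=P$.*

Otherwise take a vertex $v$ as in 2.1. The new edge at $v$ belongs to $N$, so the omitted edge does not. The omitted edge is not in $M'$ either, because $v\in V(P')$. This contradicts the choice of $(P,M)$, and proves (1).

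For each $v\in X\cup Y$ add an auxiliary vertex $v^*$ of the opposite color, and add the edge $vv^*$ to $N$. Write $X^*$ and $Y^*$ for the sets of new vertices. Every vertex of $V(P)\cup X^*\cup Y^*$ is an end of a path component of $M\cup N$. Those of these paths that are not single edges of $P$ will be called *links*. A link has a black tail and a white head. The links with both ends in $P$ form a set $\mathcal E$ of disjoint ears, and by (1) it does not reroute $P$.

(2) *On any subpath of $P$, the numbers of heads and tails of links differ by at most one.*

Remove any end of the subpath that is matched by $N$, along $P$, to a vertex outside it. In what remains, the vertices that are not ends of links form pairs of opposite colors. This proves (2).

If $m$ links run from $X^*$ to $Y^*$, take $P'=P$. Exchanging edges along any one of these links, with $h$ in place of its tail, gives a matching as required. We may therefore assume that many links run from $X^*$ to one path of $P$.

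Call a unilateral cable *fed* if its rungs belong to $\mathcal E$, and some wire in its first strong component has, in every cell, the head of a link from $X^*$. We have a long fed cable with one wire. Let $q$ be as in 2.3.

Consider a long fed cable with fewer than $q$ wires, and let $K$ be its last strong component. In every column, $K$ receives a link from outside its wires, namely a rung or a link from $X^*$. Merge columns so that it receives more than $q$ in each. Apply 3.1 to the wires of $K$, with arbitrary marked edges. By (1), outcome (ii) holds; restrict the whole cable to the corresponding interval.

More than $q$ links enter each $X_i$, so by (2) some link leaves it. Its head is on no wire of $K$. If at least half of these leaving links are ears, apply 3.2 and repeat with the resulting fed cable. By 2.3 and (1) this process cannot reach $q$ wires. So at some stage many links run from distinct columns of $K$ to $Y^*$.

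We thus obtain a cable whose digraph is a path $W_1\cdots W_r$, of length $n\ge m+2r$, such that every cell of $W_1$ receives a link from $X^*$ and every cell of $W_r$ sends a link to $Y^*$. Choose links from $X^*$ in columns $1$ and $n$. For $i<r$ choose the rungs from $W_i$ to $W_{i+1}$ in columns $i+1$ and $n-i$. Each wire now has two chosen heads, and each wire but the last has two chosen tails between them.

Define $P'$ by replacing the part of each wire between its chosen heads. For $W_1$ use the two chosen links, with their tails replaced by $h$. For $W_{i+1}$ use the two chosen rungs into it and the part of $W_i$ between their tails.

The vertices dropped from $W_i$ with $i<r$ form the interiors of two paths from a head to a tail, and so can be matched. Those dropped from $W_r$ form a path $R$ with black ends, so $R\setminus x$ has a perfect matching for every black $x\in V(R)$. At least $m$ such vertices $x$ are tails of links to vertices $y^*$. Exchanging edges along such a link leaves $y$ uncovered instead of $x$, as required. □

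## 4. Rank

Let $G$ have a perfect matching. A set $W\subseteq V(G)$ is *closed* if it includes all neighbors of its black vertices. Its *order* is its number of white vertices minus its number of black vertices. For every perfect matching $M$, this is the number of edges of $\vec G(M)$ leaving $W$. Unions and intersections of closed sets are closed, and the order is modular and nonnegative.

Let $\theta\ge5$. A set $S\subseteq V(G)$ with $|S|\ge5$ is *$\theta$-unbreakable* if every closed set of order less than $\theta$ includes fewer than $|S|/4$ or more than $3|S|/4$ of its members. Fix such a set $S$. For each closed set $W$ of order less than $\theta$, one of $W$ and $V(G)-W$ includes fewer than $|S|/4$ members of $S$. We call that one *small*, of the *first* or *second kind* respectively, and give it the order of $W$. If two small sets of the same kind have total order less than $\theta$, then their union and intersection are small of that kind, with the same total order.

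The *rank* of a set of vertices, or of a subgraph, is the least total order of a family of small sets covering it. This is an adaptation of the rank function of a tangle [12]. Rank is monotone and subadditive, and a single vertex has rank at most one. The set $S$ has rank at least $\theta$, since a cover of smaller total order could be merged into two small sets. These notions do not depend on a choice of matching, and are unchanged if the colors are exchanged.

A set $I$ is *independent* if its rank is $|I|$. Equivalently, $|I\cap A|$ is at most the order of $A$ for every small set $A$.

**4.1.** *Let $1\le t\le\theta/4$.*

(i) *Every set of rank at least $3t$ has an independent subset of size $t$. This holds even for $t\le\theta/2$.*

(ii) *Let $M$ be a matching that covers all but at most one vertex of each color. If $X$ and $Y$ have rank at least $6t$, then $\vec G(M)$ has $t$ disjoint directed paths from $X$ to $Y$.*

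(iii) *Let $M$ be a perfect matching, and consider disjoint directed paths of $\vec G(M)$ from one independent set to another. A set of rank $r$ meets at most $2r$ of them.*

*Proof.* For (i), let $I$ be a maximal independent subset of the given set $X$, and suppose that $|I|<t$. Call a small set $A$ *tight* if its order is $|I\cap A|$. By maximality every vertex of $X-I$ lies in a tight set. By modularity the union of two tight sets of the same kind is tight. Thus $X$ is covered by $I$ and at most two tight sets, and has rank less than $3t$, a contradiction.

For (ii), take an independent $X'\subseteq X$ of size $2t$. If the paths do not exist, Menger's theorem gives fewer than $t$ vertices meeting all directed paths from $X'$ to $Y$. Adding their partners under $M$ gives a set $T$ with fewer than $t$ vertices of each color. Let $W$ consist of the vertices reachable from $X'-T$ in $\vec G(M)\setminus T$, the partners of the black vertices of $X'-T$, and the white vertices of $T$.

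The set $W$ is closed. Each of its white vertices is in $T$, is uncovered, or has its partner in $W$. Hence its order is at most $t$. Since $|X'\cap W|>t$, it is not small, and so its complement is. But $|Y\cap W|<3t$, so $Y$ has rank less than $4t$, a contradiction.

For (iii), a path meeting a small set of the first kind ends in it or leaves it. A path meeting one of the second kind starts in it or enters it. In each of these four cases the number of paths is at most the order of the set. □

## 5. Freeing vertices

In this section and in 6.1, $G$ has a perfect matching and rank refers to a $\theta$-unbreakable set. *Each statement about rank is asserted for all $\theta$ sufficiently large in terms of its numerical parameters.*

Let $P$ be a $\pi$-linkage, let $M$ be a matching of $G\setminus V(P)$, and let $u\notin V(P)$ be uncovered. An *alternating tree* rooted at $u$ is a tree in $G\setminus V(P)$ in which every path from $u$ alternates with respect to $M$, and every vertex other than $u$ is matched by an edge of $M$ in the tree. Its *even* vertices are those with the color of $u$. Deleting an even vertex, or the path between two even vertices, leaves a forest with a perfect matching.

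In the next two lemmas $M$ covers all of $G\setminus V(P)$ except a black vertex $u$ and a white vertex $v$, and $T^+$ and $T^-$ are alternating trees rooted at $u$ and $v$.

**5.1.** *For all $k$ and $m$ there exists $t$ with the following property. Suppose that $T^+$ and $T^-$ are disjoint, and that $\vec G(\overline M)\setminus V(T^-)$ has $t$ disjoint directed paths from $T^+$ to a set $Y$ of black vertices outside $T^+$. Then $G\setminus V(T^-)$ has a $\pi$-linkage $P'$ such that, for at least $m$ vertices $y\in Y-V(P')$, the graph $G\setminus(V(T^-\cup P')\cup\{y\})$ has a perfect matching.*

*Proof.* Let $G'=G\setminus V(T^+\cup T^-)$. Then $(G',\pi)$ has a solution. The part of each given path after its last vertex in $T^+$ starts at a white neighbor of an even vertex of $T^+$, and begins and ends with an edge of $\overline M$. Exchanging edges along these parts gives a matching of $G'$ that misses precisely their ends.

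Apply 3.3 to $G'$, and then replace $h$ by $T^+$. If $h$ lies in the linkage, use the path between two suitable even vertices of $T^+$, possibly equal. If $h$ is matched, use one even vertex. In either case the rest of $T^+$ can be matched. □

**5.2.** *For every $k$ there exists $\rho$ such that, if $T^+$ and $T^-$ have rank at least $\rho$, then some solution has its linkage disjoint from $T^-$ and uses no edge joining $u$ and $v$. The same holds with $T^+$ in place of $T^-$.*

*Proof.* By symmetry it suffices to prove the first assertion. Neither tree includes the root of the other. Suppose that the trees meet, or that an edge other than $uv$ joins an even vertex of one to an even vertex of the other. Then there is an augmenting path from $u$ to $v$ avoiding $P$ and the edge $uv$, and we are done.

Otherwise, 4.1(ii) gives many disjoint directed paths from $T^+$ to $T^-$. Discard any that uses $uv$, and stop each of the others just before its first vertex in $T^-$. Each now ends at a black vertex outside $T^+$ that is adjacent to an even vertex of $T^-$. Apply 5.1 with $m=1$. Match the resulting vertex $y$ to such a neighbor, and match the rest of $T^-$ within itself. □

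A *free path* of a solution $(P,M)$ is a directed path of $\vec G(\overline M)$ disjoint from $P$.

**5.3.** *For all $k$ and $\rho$ there exists $t$ such that, if $(P,M)$ is a solution and $P$ has rank at least $t$, then some solution has a free path of rank at least $\rho$.*

*Proof.* Suppose not. Then every ear has rank at most $\rho+1$. We also have the following.

(1) *Let $\mathcal E$ be a set of disjoint ears, and let $F$ be a subpath of $P$ whose interior has rank at least $\rho$ and meets no member of $\mathcal E$. Then the linkage of every solution in $G(\mathcal E)$ includes $F$.*

The internal vertices of $F$ have degree two in $G(\mathcal E)$. A linkage omitting an edge of $F$ therefore avoids its interior. The matching then alternates along $F$, so the interior is a free path, a contradiction. This proves (1).

Call a unilateral cable *heavy* if each wire includes an independent set meeting all its cells. By 4.1(i) there is a long heavy cable with one wire. Let $q$ be as in 2.3.

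(2) *A sufficiently long heavy cable with fewer than $q$ wires can be extended, as in 3.2, to a heavy cable of any prescribed length.*

Let $W$ be a wire in its last strong component $K$, and let $A=48q^2(\rho+2)$. Restrict and merge so that the length is $2n$, with $n$ large, and $W$ has an independent set $I$ with exactly $A$ vertices in each cell. In the $g$th cell of $W$ choose a subpath $F_g$ of rank $\rho+2$. The union $Z$ of these paths and all the rungs has rank at most $2nq^2(\rho+2)=An/24$.

By 4.1(ii) there are $An/6$ disjoint directed paths from the left half of $I$ to its right half. By 4.1(iii) at least $An/12$ of them avoid $Z$; retain only those. Each column is the start of at most $A$ of them, and $2q\le A/24$. Hence at least $n/24$ columns are each the start of more than $2q$. Restrict to the left half of the cable, and merge so that every column has this property.

Let $\mathcal E$ consist of the rungs and all ears that are subpaths of the retained paths. These ears are disjoint. Apply 3.1 to $K$, taking the marked edges in the paths $F_g$. By (1), outcome (ii) holds, with $m$ as large as we wish. Restrict the whole cable accordingly.

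More than $2q$ retained paths start in $X_i$, and all of them end outside it. At most $2q$ edges of $P$ have exactly one end in $X_i$. So one of these paths includes an ear with tail in $X_i$ and head outside it, and that head is on no wire of $K$. The $m$ ears so obtained lie on different paths. By 4.1(iii) their heads have rank at least $m/2$, and by 4.1(i) many of the heads form an independent set. Applying 3.2 to the corresponding ears proves (2).

Repeating (2) gives a long heavy cable with $q$ wires. Merge columns so that each cell has rank at least $\rho+2$. Then merge again, choosing the retained rungs from distinct, nonconsecutive old columns, other than the first and last. On each side of each end of a retained rung there is now an old cell meeting no retained rung. By (1), every solution in the graph formed by $P$, $M$ and these rungs keeps in its linkage all edges of $P$ at the ends of the rungs. By 2.1 the rungs do not reroute $P$, contrary to 2.3. □

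**5.4.** *For all $k$ and $m$ there exists $t$ such that, if $(G,\pi)$ has a solution and $Y$ has rank at least $t$, then the linkage of some solution avoids at least $m$ vertices of $Y$.*

*Proof.* Let $\rho$ be as in 5.2. We may assume that $m\ge\rho$. By 4.1(i) and symmetry we may also assume that $Y$ is a large independent set of black vertices.

Suppose the result fails. Then the linkage of any solution has large rank. By 5.3 some solution $(P,M)$ has a free path of large rank, which we may take to begin and end with edges of $M$. This path includes fewer than $m$ vertices of $Y$. Choose an edge $vu\in M$ on it such that the initial part $T^-$ ending at $v$ has rank $\rho$ or $\rho+1$. Let $T^+$ be the final part starting at $u$. These are disjoint alternating trees for $M-\{vu\}$, and $T^+$ has large rank.

By 4.1 there are many disjoint directed paths from an independent subset of $T^+$ to $Y-V(T^+)$, and at most $2(\rho+1)$ of them meet $T^-$. By 5.1 we obtain a linkage $P'$, vertices $y_1,\dots,y_m\in Y$, and perfect matchings $M_i$ of $G\setminus(V(T^-\cup P')\cup\{y_i\})$.

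For $i>1$, the set $M_1\triangle M_i$ includes an alternating path from $y_1$ to $y_i$. Add to $M_1$ the edges of $M$ in $T^-$. With respect to this matching, there is an alternating tree rooted at $y_1$ that includes all of $y_1,\dots,y_m$. Its rank is at least $\rho$. By 5.2 the linkage of some solution avoids this tree, a contradiction. □

## 6. Proof of the structural theorem

Let $(P,M)$ be a solution and let $e=vu\in M$, where $u$ is black. An *out-tree* at $e$ is an alternating tree for $M-\{e\}$ rooted at $u$. An *in-tree* is one rooted at $v$. The vertices other than $v$ that are reachable from $u$ by free paths form the vertex set of an out-tree.

By 5.2 an essential edge cannot have both an out-tree and an in-tree of large rank. The next lemma produces one of these trees while preserving the other.

**6.1.** *For all $k,\rho,c,m$ there exists $n$ with the following property. Let $(P,M)$ be a solution. Let $e_1,\dots,e_n\in M$ be distinct, and suppose that an end of each can be chosen so that the chosen ends form an independent set. For each $i$ let $e_i\in F_i\subseteq M$, where $V(F_i)$ has rank at most $c$. Then there is a solution $(P',M')$ such that, for at least $m$ indices $i$, we have $F_i\subseteq M'$ and there is an out-tree at $e_i$ of rank at least $\rho$. The same holds for in-trees.*

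*Proof.* By symmetry we treat out-trees. We may assume that fewer than $m$ of the edges already have such a tree, and discard those. From each remaining edge, free paths reach fewer than $\rho$ chosen ends of other edges. A digraph of bounded out-degree has a stable set of linear size. So we can retain many edges with no free path from any of them to the chosen end of another.

Split the retained chosen ends into two halves. By 4.1(ii) there are many disjoint directed paths from one half to the other, and each must meet $P$. For the path starting on $e_i$, let $x_i$ be its first vertex in $P$, and let $Q_i$ be the part before $x_i$. Then $x_i$ is white, and $Q_i$ has rank at most $\rho$. Add $M\cap E(Q_i)$ to $F_i$. Now $V(F_i)$ includes $V(Q_i)$ and has rank at most $c+\rho$.

By 4.1(iii) and (i), many of the vertices $x_i$ form an independent set $I$ in one path of $P$. Choose $\theta'$ large enough that 5.4 applies, with the given $k$ and $m$, whenever rank refers to a $\theta'$-unbreakable set and $Y$ has rank at least $\theta'$. Let $s=16\theta'$, and let $A$ be large in terms of $\theta'$, $c$ and $\rho$.

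Choose $s$ disjoint subpaths of $P$, called *sections*, each including $A$ vertices of $I$ and no terminal. In each section select a vertex $x_i\in I$ with at least $\rho$ members of $I$ on each side. Then choose a subpath $X_i$ of the section through $x_i$, such that both components of $X_i\setminus x_i$ have rank $\rho$. Let $S'$ be the set of the $s$ selected vertices. From now on $i$ ranges over the selected indices.

Let $G'$ be obtained from $G$ by deleting all the sets $V(F_i)$, and all edges outside $P$ that are incident with some $X_i$. The solution $(P,M)$ restricts to a solution in $G'$.

(1) *$S'$ is $\theta'$-unbreakable in $G'$.*

Suppose that a closed set $W$ of $G'$ has order less than $\theta'$ and includes between $s/4$ and $3s/4$ members of $S'$. The path of $P$ including the sections is directed, so fewer than $2\theta'=s/8$ of its edges have exactly one end in $W$. Hence at least $s/8$ sections lie inside $W$, and at least $s/8$ lie outside it.

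By 4.1(ii), applied in $G$, there are $\lfloor As/48\rfloor$ disjoint directed paths from $I\cap W$ to $I-W$. By 4.1(iii) at most $2s(c+3\rho+1)$ of them meet any of the sets $V(F_i)\cup V(X_i)$. Since $A$ is large, at least $\theta'$ of the paths lie in $G'$. Each of those leaves $W$, a contradiction. This proves (1).

Apply 5.4 in $G'$ with $Y=S'$, and add all the sets $F_i$ to the resulting matching. We obtain a solution $(P',M')$ in $G$ with $x_i\notin V(P')$ for at least $m$ indices $i$. For such an index, the vertices of $X_i$ have degree two in $G'$. Hence $P'$ avoids $X_i$, and $M'$ alternates along it. Follow $Q_i$ to $x_i$, and continue along $X_i$ in the direction of the edge of $M'$ at $x_i$. This is a free path, and it yields the required out-tree. □

**6.2.** *For every $k$ there exists $\theta$ such that, if $(G,\pi)$ has a solution and rank refers to a $\theta$-unbreakable set, then the set of ends of essential edges has rank less than $\theta$.*

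*Proof.* Suppose not, and let $\rho$ be as in 5.2. By 4.1(i) there is a large independent set of ends of essential edges. By 5.4 many of these vertices lie outside the linkage of some solution $(P,M)$. The corresponding essential edges must belong to $M$.

Apply 6.1 to these edges, with $F_i=\{e_i\}$. We obtain a solution in which many of them belong to the matching and have out-trees of rank at least $\rho$. Prune each tree until its rank is $\rho$ or $\rho+1$.

Now apply 6.1 for in-trees, with $m=1$, letting $F_i$ consist of $e_i$ and the matching edges of its out-tree. In the resulting solution some essential edge $e$ has both an out-tree and an in-tree of rank at least $\rho$. By 5.2 some solution does not use $e$, a contradiction. □

*Proof of 1.4.* Let $\theta$ be as in 6.2. If $|S|<5$ take $Z=S$. Otherwise identify $S$ with the set of white ends of its members. If $W$ is closed and $Z$ includes the edges of $M_0$ with exactly one end in $W$, then every strong component of $D(G,M_0)\setminus Z$ lies inside or outside $W$. The number of those edges is the order of $W$.

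If $S$ is not $\theta$-unbreakable, apply this to a closed set witnessing that fact. Then (i) holds for every strong component. If $S$ is $\theta$-unbreakable, then by 6.2 the ends of the essential edges are covered by small sets of total order less than $\theta$. Let $Z$ consist of the edges of $M_0$ with exactly one end in one of these sets. A strong component violating (ii) lies in a small set, and so satisfies (i). □

## 7. An algorithm for central linkages

Let $\theta$ be as in 1.4, let $K=4\theta+3$, and let $L=8(K+1+\theta)+4k$.

A *type* on $X\subseteq V(G)$ is a pair $(U,\sigma)$, where $U\subseteq X$ and $\sigma$ is a set of disjoint pairs of vertices of $X-U$. Its *size* is $|U|+2|\sigma|$. A set of edges *has* this type if it consists of disjoint paths joining the pairs in $\sigma$, and a matching disjoint from those paths, together covering precisely $X-U$. The following proves 1.3.

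**7.1. ALGORITHM.**

*Input. A bipartite graph $G$ on $n$ vertices, and a pattern $\pi$ of order $k$.*

*Output. A solution, or a valid statement that there is none.*

*Running time. $n^{O(L)}$.*

*Description.* Find a perfect matching $M_0$. If there is none, there is no solution. Number the edges $e_1,\dots,e_p$, with those of $M_0$ first, and give $e_i$ weight $2^i$. For $|M_0|\le i\le p$ let $G_i$ be the spanning subgraph with edges $e_1,\dots,e_i$, and let $D_i=D(G_i,M_0)$.

Construct a family $\mathcal X$ as follows. Consider every $i$, all $Z,Z'\subseteq M_0$ with $|Z|\le K+1$ and $|Z'|\le\theta$, and every $C$ that is either a strong component of $D_i\setminus Z$ or the whole vertex set. Fix a topological order $C_1,\dots,C_s$ of the strong components of $D_i[C]\setminus Z'$. Put into $\mathcal X$ the sets
$$X_j=(Z'\cap C)\cup C_1\cup\dots\cup C_j\qquad(0\le j\le s).$$

Maintain a table with a place for each $X\in\mathcal X$ and each type on $X$ of size at most $L$. Each place holds the lightest edge set of that type found so far, if any. Repeat the following $|\mathcal X|$ times. For every $X\in\mathcal X$, form every union of at most two table entries and at most $L$ further edges. Retain the edges with both ends in $X$, and use the resulting set to update the place of each type that it has.

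Finally, output the entry for $V(G)$ of type $(\emptyset,\pi)$. If there is none, report that there is no solution.

*Correctness.* The time bound is clear, and any entry that is output gives a solution. Suppose that a solution exists. Choose a solution $(P,M)$ with $E^*=E(P)\cup M$ of minimum weight. Let $E^*[X]$ be the set of edges of $E^*$ with both ends in $X$, and let $\partial(X)$ be the number with exactly one end in $X$.

The set $E^*[X]$ has a natural type, in which $\sigma$ pairs the ends of the nontrivial components of $P[X]$, and $U$ consists of the vertices not covered by $E^*[X]$. Its size is at most $\partial(X)+2k$. Any edge set of this type can replace $E^*[X]$ in the solution, so $E^*[X]$ is the unique lightest one. Call $X$ *solved* once this set is in its place in the table. A solved set remains solved.

Let $H_i$ be obtained from $G_i$ by adding $E^*$, and let $D_i^*=D(H_i,M_0)$. Call the edges of $E^*-E(G_i)$ *late*. They are essential for $(H_i,\pi)$, because a solution omitting one would be lighter than $E^*$. An *$(i,t)$-piece* is a strong component $C$ of $D_i^*\setminus Z$, for some $Z$ with $|Z|\le t$, such that no late edge has both ends in $C$. It is then also a strong component of $D_i\setminus Z$.

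(1) *Let $C$ be an $(i,K+1)$-piece, or let $i=p$ and $C=V(G)$. Let $|Z'|\le\theta$. If each strong component of $D_i[C]\setminus Z'$ is included in a solved set, then $C$ becomes solved.*

Take $Z$ as in the definition of a piece, or $Z=\emptyset$ in the second case, and define $X_j$ as above. A directed walk of $D_i^*$ that has both ends in $X_j$ and avoids $Z\cup Z'$ stays in $C$, and hence stays in $X_j$.

Now $E^*$ is the union of the perfect matching $\overline M$ and a matching that misses only the terminals. In $D_i^*$ the first gives disjoint directed circuits, and the second gives disjoint directed circuits and at most $k$ paths. Whenever one of these leaves $X_j-Z'$ and returns, it passes through $Z\cup Z'$. Thus $\partial(X_j-Z')\le4|Z\cup Z'|+2k$, and so $\partial(X_j)\le8|Z\cup Z'|+2k$. The natural type on $X_j$ therefore has size at most $L$.

The set $E^*[X_0]$ has at most $L$ edges, so $X_0$ is solved in the first round. Once $X_{j-1}$ is solved, $E^*[X_j]$ is obtained in the next round from its entry, the entry of a solved set including $C_j$, and the at most $L$ edges of $E^*$ leaving $X_{j-1}$. This proves (1).

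(2) *If all $(i,K)$-pieces are solved, then all $(i,K+1)$-pieces become solved.*

Let $C$ be an $(i,K+1)$-piece, defined by $Z$. Apply 1.4 to $H_i$ with $S=Z$, and call the resulting set $Z'$. A strong component $C'$ of $D_i[C]\setminus Z'$ is a strong component of $D_i^*\setminus(Z\cup Z')$. It lies in a strong component $B$ of $D_i^*\setminus Z'$.

If $B$ includes no end of an essential edge, then $B$ is an $(i,\theta)$-piece, and so is solved. Otherwise $|Z\cap B|\le3(K+1)/4$. In that case $C'$ is a strong component of $D_i^*\setminus(Z'\cup(Z\cap B))$, and
$$|Z'\cup(Z\cap B)|\le\theta+3(K+1)/4=K.$$
So $C'$ itself is solved. Now (2) follows from (1).

(3) *If all $(i-1,K+1)$-pieces are solved, then all $(i,K)$-pieces become solved.*

Let $C$ be an $(i,K)$-piece, and let $Z'$ consist of one vertex of $D_i$ incident with $e_i$. Every strong component of $D_i[C]\setminus Z'$ is an $(i-1,K+1)$-piece. So (3) follows from (1).

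For $i=|M_0|$ every piece $C$ is a single vertex of $D_i$, and is solved by (1) with $Z'=C$. By (2) and (3), all $(p,K)$-pieces become solved. These include the strong components of $D_p$, so $V(G)$ becomes solved by (1). Each step of this argument derives one member of $\mathcal X$ in one round from members derived earlier. Hence $|\mathcal X|$ rounds suffice. □

## 8. Testing containment

*Proof of 1.2.* To test whether $G$ contains $H$, try every injection $\phi:V(H)\to V(G)$ that sends adjacent vertices to opposite colors. For each edge $ab$ of $H$, either represent it by the edge $\phi(a)\phi(b)$, if present, or choose a neighbor of $\phi(a)$ and a neighbor of $\phi(b)$ as a pair of terminals. All terminals must be distinct and outside $\phi(V(H))$. There are polynomially many choices, each giving a pattern of order at most $|E(H)|$ in $G\setminus\phi(V(H))$. The graph $G$ contains $H$ if and only if one of these patterns has a solution. We decide this by 7.1, or by a perfect matching algorithm if the pattern is empty.

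For weak containment we use the description of matching minors by trees from [11] and [3]. Call a tree *barycentric* if its two color classes are designated *even* and *odd*, and every odd vertex has degree two. Deleting a subtree whose leaves are even, or a single even vertex, leaves a forest with a perfect matching.

If $G$ weakly contains $H$, then it has disjoint barycentric trees $T_a$, for $a\in V(H)$, whose union is central, such that for each $ab\in E(H)$ some edge joins even vertices of $T_a$ and $T_b$. This follows by induction on the number of bicontractions. Indeed, when a vertex $u$ with neighbors $a$ and $b$ is bicontracted, reduce $T_u$ to the path between its two attachments, and unite that path with $T_a$, $T_b$ and the two joining edges.

Reduce each $T_a$ to the minimal subtree including its attachments, or to one even vertex if it has none. The union remains central, and each tree now has a bounded number of leaves. Together with the joining edges, the trees form an even subdivision of a graph $H'$ whose size is bounded in terms of $H$, and from which $H$ can be obtained by bicontractions. Conversely, if $G$ contains such a graph $H'$, then it weakly contains $H$. It therefore suffices to test containment of finitely many graphs. □

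Taking $H=K_{3,3}$ turns 1.1 directly into a polynomial-time algorithm for Pólya's problem, although a much slower one than that of [15]. Our proofs use the bipartition throughout, and do not settle the corresponding problems for nonbipartite graphs.
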